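\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\GG{\mathbb{G}} \def\TT{\mathbb{T}} \def\HH{\mathbb{H}}
\def\ZZ{\mathbb{Z}} \def\CC{\mathbb{C}} \def\FF{\mathbb{F}}
\def\Ql{\overline{\mathbb{Q}}_\ell} \def\Zl{\overline{\mathbb{Z}}_\ell}
\def\OC{\mathcal{O}} \def\WC{\mathcal{W}} \def\SC{\mathcal{S}} \def\PC{\mathcal{P}}
\def\EG{\mathfrak{E}} \def\RG{\mathfrak{R}} \def\ZG{\mathfrak{Z}} \def\cc{\mathfrak{c}}
\def\sG{\mathsf{G}} \def\sN{\mathsf{N}} \def\sU{\mathsf{U}} \def\sL{\mathsf{L}}
\def\HG{\hat G} \def\HM{\hat M} \def\HT{\hat T}
\def\Fr{\mathrm{Fr}} \def\LL{\mathrm{LL}} \def\lt{\mathrm{lt}}
\def\Hom{\mathrm{Hom}} \def\End{\mathrm{End}} \def\ind{\mathrm{ind}}
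\def\Ad{\mathrm{Ad}} \def\tr{\mathrm{tr}}

\title{Local Langlands in families in depth zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an unramified reductive group over a non-archimedean local field of residue characteristic $p$. We prove that, over $\overline\ZZ[\frac1p]$, the endomorphism ring of the depth zero part of the Gelfand--Graev representation of $G$ is the ring of invariant functions on the moduli space of tame Langlands parameters. This is the depth zero case, for these groups, of the conjecture of Dat, Helm, Kurinczuk and Moss known as local Langlands in families. It holds for every root system and every $p$, and no prime other than $p$ is inverted. It classifies the generic depth zero representations in every characteristic $\ell\neq p$, and it attaches a family of admissible representations to every family of tame parameters. The proof filters both rings by dominant cocharacters and compares leading terms. The main new ingredient is a supply of integral functions on the moduli space, obtained as traces on the coherent cohomology of partial Springer fibres.
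\end{abstract}

\maketitle
\tableofcontents

\section{Main results}

Let $F$ be a non-archimedean local field with residue field $k=\FF_q$ of characteristic $p$, and let $\GG$ be a reductive group scheme over $\OC_F$. Put $G=\GG(F)$, $K=\GG(\OC_F)$ and $\sG=\GG(k)$, and let $K_1$ be the kernel of $K\to\sG$. We use similar notation for subgroups. Fix a Borel subgroup, with maximal torus $\TT$ and unipotent radical $N$. Fix also a generic character $\psi$ of $N$ that is trivial on $N\cap K_1$ and induces a generic character of $\sN$. Every Whittaker datum of an unramified group has this form for a suitable $K$. Our coefficient ring is $R=\overline\ZZ[\frac1p]\subset\CC$.

On the group side, let $\WC$ be the depth zero summand of the Gelfand--Graev representation $\ind_N^G\psi$ over $R$, and put $\EG(G)=\End_{RG}(\WC)$. On the parameters side, choose a lift $\Fr$ of Frobenius and a generator $\gamma$ of tame inertia. The moduli space of tame parameters of \cite{DHKM1} is
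$$Z^1=\{(\sigma,\Phi)\in\HG\times(\HG\rtimes\Fr),\ \Phi\sigma\Phi^{-1}=\sigma^q\}.$$
It is flat over $R$, with reduced generic fibre \cite{DHKM1}. Put $\RG(G)=\OC(Z^1_R)^{\HG}$. We prove the following.

\begin{theorem}\label{thm_main}
There is a unique isomorphism of $R$-algebras
$$\LL_G:\ \RG(G)\xrightarrow{\ \sim\ }\EG(G)$$
such that, for every irreducible $\psi$-generic complex representation $\pi$ of depth zero and every $r\in\RG(G)$, the element $\LL_G(r)$ acts on the line $\Hom_G(\WC,\pi)$ by the scalar $r(\varphi_\pi)$.
\end{theorem}

Here $\varphi_\pi$ is the semisimple parameter given by Deligne--Lusztig theory and central characters, in the spirit of \cite{DR}. We recall its definition below. When $F$ has characteristic $p$ we show that it is the Fargues--Scholze parameter of $\pi$.

In \cite{DHKM2}, Dat, Helm, Kurinczuk and Moss use the Fargues--Scholze morphism to show that, in bounded depth, the integral Bernstein center is \emph{finite} over the ring of functions on parameters. Their conjecture of local Langlands in families \cite{DHKM1,DHKM3} predicts much more: on the Gelfand--Graev representation, one should get an \emph{isomorphism}. For $\mathrm{GL}_n$ this is a theorem of Helm and Moss \cite{HM}, proved with gamma factors and a converse theorem. For classical groups it is proved in \cite{DHKM3} after inverting the non-banal primes. Zhu \cite{Zhu} has established a categorical correspondence in depth zero over $\Ql$, and for the unipotent part over $\overline\FF_\ell$ with $\ell$ large. The analogous problem for finite reductive groups is studied in \cite{BK,LS,Et}, and a characteristic zero analogue for the commuting stack in \cite{LNY}. Theorem \ref{thm_main} includes the exceptional groups, the non-banal primes, and the bad primes $2$, $3$ and $5$.

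Here are three consequences.

\begin{corollary}\label{cor_modl}
Let $C$ be an algebraically closed field over $R$, for example $\overline\FF_\ell$ with $\ell\neq p$. Then $\LL_G$ induces a bijection between the isomorphism classes of irreducible $\psi$-generic $CG$-modules of depth zero and the conjugacy classes of semisimple tame parameters over $C$.
\end{corollary}

The next statement extends the families of Emerton and Helm \cite{EH} to these groups, in depth zero.

\begin{corollary}\label{cor_families}
Let $R'$ be a noetherian $\Zl$-algebra with $\ell\neq p$, fix a map $R\to\Zl$, and let $\varphi\in Z^1(R')$. Then $V_\varphi=\WC\otimes_{\EG(G),\varphi}R'$ is an admissible $R'G$-module, and $(V_\varphi)_{N,\psi}$ is free of rank one. At each geometric point of $\mathrm{Spec}\,R'$, the fibre of $V_\varphi$ has a unique irreducible quotient, namely the generic representation attached to the semisimplified fibre of $\varphi$.
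\end{corollary}

\begin{corollary}\label{cor_blocks}
Assume that the center of $\GG$ is a torus. Then $\RG(G)$ is a retract of the depth zero Bernstein center $\ZG_R(G)_0$. Two irreducible generic $\overline\FF_\ell G$-modules of depth zero lie in the same block if and only if their parameters lie on the same connected component of $Z^1_{\overline\FF_\ell}$.
\end{corollary}

We do not prove the full conjecture: ramified groups and positive depth are not treated. For tame groups and large $p$, Dat and Fintzen \cite{DF} identify every block over $R$ with the depth zero block of a twisted Levi subgroup. Theorem \ref{thm_main} applies to that subgroup when it is unramified, but we do not show that their equivalences preserve Gelfand--Graev representations.

\medskip
Let us define $\varphi_\pi$. Assume first that the center of $\GG$ is a torus, so that $\HG$ has simply connected derived group. Let $\Gamma=\Gamma_G=\mathrm{Ind}_{\sN}^{\sG}\psi$, and let $\SC_G$ be the set of semisimple classes $s$ of $\HG(\CC)$ such that $\Fr(s)$ is conjugate to $s^q$. By local class field theory, a character $\theta$ of a maximal torus of $\sG$ gives a tame homomorphism $\varphi_\theta:I_F\to\HT$, and $s=\varphi_\theta(\gamma)$ represents its geometric conjugacy class. We use the following standard facts, see \cite[\S10]{DL} and \cite[Ch.~14]{DM}.
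\begin{enumerate}
\item[(D1)] $\Gamma_\CC=\bigoplus_{s\in\SC_G}\chi_s$, where $\chi_s$ is irreducible and lies in the geometric series of $s$. Up to a power of $p$, its degree is $|\sG|/|C_s|$. Here $C_s$ is the centralizer of the corresponding element in the finite dual group.
\item[(D2)] For a standard parabolic subgroup $MU$, the coinvariants $\Gamma_{\sU}$ are isomorphic to $\Gamma_M$. Harish-Chandra restriction respects geometric series.
\item[(D3)] The cuspidal $\chi_s$ are the characters $\pm R_{\TT'}(\theta)$ such that $\TT'$ is elliptic and the centralizer of $s$ in $\HG$ is a torus.
\end{enumerate}
Let $\varpi\in F^\times$ be the image of $\Fr$ under the reciprocity map, normalized as in \cite{FS}. It has valuation $\pm1$, and the sign plays no role. Put $\Lambda=X_*(\TT)^{\Fr}=X^*(\HT)^{\Fr}$, and embed it in $T$ by $\lambda\mapsto\lambda(\varpi)$. For a standard Levi subgroup $M$, let $\Lambda_M\subset\Lambda$ consist of the cocharacters that are central in $M$. Each $\nu\in\Lambda_M$ is a character of $\HM\rtimes\langle\Fr\rangle$ that is trivial on $\Fr$.

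A \emph{cuspidal pair} $\cc=(M,\chi)$ consists of a standard Levi subgroup and a cuspidal constituent $\chi$ of $(\Gamma_M)_\CC$. Let $s\in\HT$ represent its class. By (D2), every element of $\SC_G$ comes from a cuspidal pair. By (D3), the elements $\Phi\in\HM\rtimes\Fr$ with $\Phi s\Phi^{-1}=s^q$ form one coset of $\HT$, and their fixed lattice in $X^*(\HT)$ is $\Lambda_M$. So, given $\omega:\Lambda_M\to\CC^\times$, exactly one $\HT$-conjugacy class of such $\Phi$ satisfies $\nu(\Phi)=\omega(\nu)$ for all $\nu\in\Lambda_M$. We put
$$\varphi_{\cc,\omega}=(s,\Phi),\qquad \tau_{\cc,\omega}=\ind_{\Lambda_M(M\cap K)}^{M}(\omega\otimes\chi).$$
The representation $\tau_{\cc,\omega}$ is irreducible and cuspidal \cite{MP}. By Lemma \ref{lem_W} and \cite{MP}, every generic irreducible $\pi$ of depth zero embeds in a normalized parabolic induction $i_P\tau_{\cc,\omega}$. We set $\varphi_\pi=\varphi_{\cc,\omega}$. The theorem shows that its conjugacy class is independent of the choices.

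For general $\GG$, with center $Z$, the group $\tilde\GG=(\GG\times\TT)/Z$ has center $\TT$. We let $\varphi_\pi$ be the image of $\varphi_{\tilde\pi}$, where $\tilde\pi$ is a generic irreducible representation of $\tilde G$ of depth zero in whose restriction $\pi$ occurs.

\medskip
We now describe the proof. The essential case is that where the center is a torus and $F=k((t))$. As in \cite{DHKM2}, the link between the two sides is the construction of Fargues and Scholze. We need the following properties of their parameters $\varphi^{\rm FS}_\pi$, for such $G$ and $F$.
\begin{enumerate}
\item[(FS1)] \emph{Integrality.} For $\ell\neq p$, there is a morphism $\OC(Z^1(W_F,\HG)_{\Zl})^{\HG}\to\ZG_{\Zl}(G)$ through which $r$ acts on an irreducible $\pi$ by $r(\varphi_\pi^{\rm FS})$ \cite[Thm.~VIII.3.6 and Ch.~IX]{FS}. The hypothesis $\ell\nmid|\pi_0Z(\GG)|$ of loc.~cit.\ holds for every $\ell$.
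\item[(FS2)] \emph{Compatibilities.} The parameters are compatible with class field theory for tori, twisting by characters, central characters, normalized parabolic induction, and homomorphisms inducing an isomorphism of adjoint groups \cite[Thm.~I.9.6]{FS}.
\item[(FS3)] \emph{Independence of $\ell$.} The parameter of a complex representation depends neither on $\ell$ nor on the isomorphism $\CC\simeq\Ql$ \cite[Thm.~1.1]{Sch}.
\item[(FS4)] \emph{Local-global compatibility.} If $\rho$ is a global parameter attached by V.~Lafforgue \cite{Laf} to a cuspidal automorphic representation $\Pi$, then the semisimplified restriction of $\rho$ to the Weil group at a place $v$ is $\varphi^{\rm FS}_{\Pi_v}$ \cite{GL,LH}.
\end{enumerate}

In Section \ref{sec_group} we show that $\EG(G)$ is a direct sum of modules indexed by dominant cocharacters $\lambda$. The summand of index $\lambda$ is the endomorphism ring of $\Gamma_L$, where $L$ is the centralizer of $\lambda$. In Section \ref{sec_param} we construct functions in $\RG(G)$ whose leading term, in degree $\lambda$, is any prescribed class function on $\hat L$. In Section \ref{sec_inertia} we identify $\varphi^{\rm FS}_\pi$ with $\varphi_\pi$, so that (FS1) gives a map $\RG(G)\to\EG(G)$. Its surjectivity then reduces to a comparison of two finite $R$-algebras, one contained in the other, and we check that they have the same discriminant. Section \ref{sec_proof} assembles these steps and removes the hypotheses on $F$ and on the center.

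\section{Leading terms on the parameters side}\label{sec_param}

In Sections \ref{sec_param} to \ref{sec_inertia} the center of $\GG$ is a torus, except in Lemma \ref{lem_W}. Let $W$ be the absolute Weyl group. For $\nu,\lambda\in\Lambda$, write $\nu\preceq\lambda$ if $\nu$ lies in the convex hull of $W^{\Fr}\lambda$. The set
$$\Lambda^+=\{\lambda\in\Lambda,\ \lambda^{-1}(N\cap K)\lambda\subset N\cap K\}$$
is a fundamental domain for $W^{\Fr}$. On it, $\preceq$ is a partial order in which each element has finitely many predecessors. The centralizer $L_\lambda$ of $\lambda\in\Lambda^+$ is a standard Levi subgroup.

For $r\in\RG(G)_\CC$ and a cuspidal pair $\cc=(M,\chi)$, the function $\omega\mapsto r(\varphi_{\cc,\omega})$ is a Laurent polynomial $r_\cc\in\CC[\Lambda_M]$. To study it, fix one parameter $(s,\Phi_0)$ of this family and put
$$\hat H=Z_{\HG}(s),\qquad \hat A=(\HT^{\Phi_0})^\circ .$$
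The group $\hat H$ is connected. Every $\varphi_{\cc,\omega}$ is conjugate to some $(s,z\Phi_0)$ with $z\in\hat A$. The torus $\hat A$ is the maximal $\Fr$-fixed central torus of $\HM$, so its centralizer in $\HG$ is $\HM$, and its centralizer in $\hat H$ is $\HT$. Thus $\hat A$ has no zero weight on $\hat{\mathfrak h}/\hat{\mathfrak t}$, and
\begin{equation}\label{eq_inv}
1-\Ad(z\Phi_0)\ \text{ is invertible on }\hat{\mathfrak h}/\hat{\mathfrak t}\ \text{ for general }z\in\hat A.
\end{equation}

\begin{lemma}\label{lem_inj}
If $r\in\RG(G)$ and $r_\cc=0$ for all $\cc$, then $r=0$.
\end{lemma}
\begin{proof}
By \eqref{eq_inv}, the $\hat H$-conjugates of $\HT\Phi_0$ are dense in $\hat H\Phi_0$. Hence $r$ vanishes on $\{s\}\times\hat H\Phi_0$, which is the set of all parameters with first coordinate $s$. As every class in $\SC_G$ comes from a cuspidal pair, $r$ vanishes at all complex points $(\sigma,\Phi)$ with $\sigma$ semisimple. These include the closed orbits \cite[\S4]{DHKM1}. We conclude because $Z^1$ is flat and its generic fibre is reduced.
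\end{proof}

The main construction is the following.

\begin{proposition}\label{prop_trace}
Let $\lambda\in\Lambda^+$ and $L=L_\lambda$, and let $b\in R[\HT]^{W_L}=\OC(\hat L_R)^{\hat L}$. There is a function $r_{\lambda,b}\in\RG(G)$ such that, for every cuspidal pair $\cc=(M,\chi)$ with class $s$,
\begin{enumerate}
\item the Laurent polynomial $(r_{\lambda,b})_\cc$ is supported on $\{\nu\in\Lambda_M,\ \nu\preceq\lambda\}$;
\item if $M\subset L$, the coefficient of $\lambda$ in it is $b(s)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By linearity we may take $b$ with integer coefficients.

\emph{Step 1: construction.} Let $Q_\lambda\supset\hat L$ be the parabolic subgroup of $\HG$ whose roots $\alpha$ satisfy $\langle\lambda,\alpha^\vee\rangle\leq0$, and let $\PC=\HG/Q_\lambda$, over $\ZZ[\frac1p]$. Let $\mathcal L$ be the $\HG\rtimes\langle\Fr\rangle$-equivariant line bundle on $\PC$ on whose fibre at $Q_\lambda$ the group $Q_\lambda$ acts by $\lambda$ and $\Fr$ acts trivially. Consider the smooth scheme
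$$Y=\{(\sigma,Q)\in\HG\times\PC,\ \sigma\in Q\}$$
and its projection $f:Y\to\HG$, which is projective. Since $\HG$ is regular, $\mathcal K=Rf_*\mathcal L$ is an equivariant perfect complex. It has two further structures. First, evaluating $b$ on the image of $\sigma$ in the Levi quotient of $Q$ gives a function on $Y$, hence an endomorphism of $\mathcal K$. Second, the map $(\sigma,Q)\mapsto(\sigma^q,Q)$ preserves $Y$ and $\mathcal L$, and so gives a morphism $\kappa:[q]^*\mathcal K\to\mathcal K$, where $[q](\sigma)=\sigma^q$.

On $Z^1$, write $\mathcal K_\sigma$ for the derived pullback of $\mathcal K$ along $\sigma$. The relation $\Phi\sigma\Phi^{-1}=\sigma^q$ gives an endomorphism
$$\mathcal K_\sigma\xrightarrow{\ \Phi\ }\mathcal K_{\sigma^q}\xrightarrow{\ \kappa\ }\mathcal K_\sigma\xrightarrow{\ b\ }\mathcal K_\sigma$$
of a perfect complex. We define $r_{\lambda,b}$ to be its trace. The construction is $\HG$-equivariant, so $r_{\lambda,b}\in\RG(G)$.

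\emph{Step 2: a fixed point formula.} We evaluate at $(s,\Phi)$, where $\Phi=z\Phi_0$ and $z\in\hat A$ is very general. The fibre of $Y$ at $s$ is the smooth variety $\PC^s$. So the smooth subvarieties $Y$ and $\{s\}\times\PC$ of $\HG\times\PC$ meet cleanly, and their $i$-th Tor sheaf is $\wedge^i\mathcal N^*$, where $\mathcal N$ is the excess bundle. Its fibre at $Q$ is the cokernel of $df$, namely
$$\mathcal N_Q=\hat{\mathfrak g}/(\mathfrak q+(1-\Ad s)\hat{\mathfrak g})=\hat{\mathfrak h}/(\hat{\mathfrak h}\cap\mathfrak q)=T_Q\PC^s .$$
Apart from the factor $b$, our endomorphism is pullback along $(\sigma,Q)\mapsto(\Phi^{-1}\sigma^q\Phi,\Phi^{-1}Q\Phi)$. At a point $Q\in\PC^s$ fixed by $\Phi$, this map acts on $T_Q\PC^s$ by $\Ad\Phi^{-1}$. It acts on $\mathcal N_Q$ by $q\,\Ad\Phi^{-1}$, because $s$ is central in $\hat H$.

Let us find these fixed points. Some power of $\Phi$ generates a dense subgroup of $\hat A$, so a fixed $Q$ contains $\hat A$. Then the parabolic subgroup $Q\cap\hat H$ of $\hat H$ contains a maximal torus that centralizes $\hat A$, and this torus must be $\HT$. Hence $Q=Q_\nu$ for some $\nu\in W\lambda$. Such a point is fixed by $\Phi$ exactly when $\nu\in\Lambda_M$. In that case $\nu\in W^{\Fr}\lambda$, and the fixed point is simple by \eqref{eq_inv}. We apply the Woods Hole formula \cite[III, 6.12]{SGA5} to each bundle $\mathcal L\otimes\wedge^i\mathcal N^*$ on $\PC^s$, and take the alternating sum:
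\begin{equation}\label{eq_WH}
r_{\lambda,b}(s,\Phi)=\sum_{\nu\in W\lambda\cap\Lambda_M}c_\nu\,\nu(\Phi)\,
\frac{\det(1-q\,\Ad\Phi^{-1}\mid T_{Q_\nu}\PC^s)}{\det(1-\Ad\Phi^{-1}\mid T_{Q_\nu}\PC^s)} .
\end{equation}
The constants $c_\nu$ are independent of $z$, and $c_\lambda=b(s)$ if $M\subset L$. This is an identity of rational functions of $z$.

\emph{Step 3: asymptotics.} Let $\xi$ be a generic cocharacter of $\hat A$, replace $z$ by $z\xi(u)$, and let $u\to\infty$. Each ratio of determinants in \eqref{eq_WH} has a finite limit. So the left side is $O(|u|^{e})$, where $e$ is the maximum of the $\langle\nu,\xi\rangle$. This proves (1).

If $M\subset L$, choose the direction of $\xi$ close to that of $\lambda$, using an invariant inner product. Then $\lambda$ is the unique element of $W\lambda$ that maximizes $\langle\nu,\xi\rangle$. Moreover $\xi$ is positive on the roots of $\hat{\mathfrak g}/\mathfrak q_\lambda$, so the ratio of index $\lambda$ tends to $1$. This proves (2).
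\end{proof}

For split $\GG$, $M=T$, $s=1$ and $b=1$, the right side of \eqref{eq_WH} is Macdonald's formula for a Hall--Littlewood polynomial, whose cohomological meaning is classical. The point of the construction is that it interpolates such polynomials integrally across all inertial classes.

We also need the part of degree zero. Let $B_G\subset\CC^{\SC_G}$ be the image of $R[\HT]^W$.

\begin{lemma}\label{lem_discB}
The $R$-module $B_G$ is free of rank $|\SC_G|$. For any basis $(b_i)$, we have $\det(b_i(s))^2\in R^\times\cdot\prod_{s\in\SC_G}|C_s|$.
\end{lemma}
\begin{proof}
The monoid of dominant weights of $\HG$ is the product of a free monoid and a lattice. So $X=\mathrm{Spec}\,\ZZ[\HT]^W$ is open in an affine space $\mathbb A^n_\ZZ$. Let $\phi$ be the endomorphism of $X$ induced by $t\mapsto\Fr^{-1}(t^q)$. Its fixed scheme $X^\phi$ is cut out by $n$ equations, and has $\SC_G$ as its set of complex points. It is covered by the finite group schemes $\{t\in\HT,\ \Fr^{-1}(t^q)=w(t)\}$, $w\in W$. Hence it is finite over $\ZZ$, and so it is a flat complete intersection.

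The completed local ring of $X_\CC$ at $s$ is $\CC[[\hat{\mathfrak t}]]^{W_s}$, where $W_s$ is the Weyl group of the centralizer of $s$. On it, $\phi$ is induced by $q$ times an automorphism of finite order, which is the twist defining $C_s$. Let $d_i$ be the degrees of the basic invariants of $W_s$, and $\epsilon_i$ the corresponding eigenvalues of this automorphism. The Jacobian determinant of our equations at $s$ is
$$\det(1-d\phi_s)=\prod_i(1-q^{d_i}\epsilon_i)=\pm|C_s|_{p'},$$
by the order formula for finite reductive groups. It is non-zero, so $X^\phi_\CC$ is reduced and $B_G=\OC(X^\phi)\otimes R$. Finally, the discriminant of a finite flat complete intersection is the norm of its Jacobian, by Tate's theorem \cite[Appendix]{MR}.
\end{proof}

\section{Leading terms on the group side}\label{sec_group}

For a facet $x$ of the reduced building of $G$, let $G_x$ be the parahoric subgroup, $G_x^+$ its pro-$p$-radical, and $\sG_x$ the quotient. Let $o$ be the vertex of $K$. The following lemma is well known over $\CC$, and holds for any center.

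\begin{lemma}\label{lem_W}
We have $\WC\simeq\ind_K^G\Gamma$. In particular $\WC$ is finitely generated and projective, and $\Hom_G(\WC,V)\simeq V_{N,\psi}$ for every $V$ of depth zero.
\end{lemma}
\begin{proof}
Put $I^+=(N\cap K)K_1$, so that $\ind_K^G\Gamma=\ind_{I^+}^G\psi$. We claim that the map $V^{I^+,\psi}\to V_{N,\psi}$ is bijective for $V$ of depth zero. By \cite[Thm.~2.4]{MS}, $V$ is the cokernel of a map $C_1\to C_0$, where $C_i$ is the sum of the $V^{G_x^+}$ over the facets of dimension $i$. Both functors are exact, so it suffices to treat $C_i$.

The $N$-orbits and the $I^+$-orbits of facets are both indexed by the facets $x$ of the standard apartment. If $G_x^+$ contains $N_a\cap K$ for some simple root $a$, then $x$ contributes to neither side, since $\psi$ is non-trivial on that group. Otherwise $x$ lies in the closed cone at $o$ opposite to $N$. Then $N\cap G_x\subset K$ and $T_1(\bar N\cap K_1)\subset G_x^+$. So $I^+x=(N\cap K)x$, and our map identifies both contributions with the $\psi$-eigenspace of $N\cap G_x$ in $V^{G_x^+}$.

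This proves the claim, for $\psi^{-1}$ as well as for $\psi$. Applying it to the depth zero summand of $C_c^\infty(G,R)$ gives the first assertion.
\end{proof}

Put $A_G=\End_{R\sG}(\Gamma)$. By (D1) it is a lattice in $\CC^{\SC_G}$.

\begin{lemma}\label{lem_discA}
For any $R$-basis $(a_i)$ of $A_G$, we have $\det(a_i(s))^2\in R^\times\cdot\prod_{s\in\SC_G}|C_s|$.
\end{lemma}
\begin{proof}
The ring $A_G$ is cut out of $R[\sG]$ by an idempotent. So evaluation at the identity, which is the form $a\mapsto|\sG|^{-1}\sum_s\chi_s(1)a(s)$, defines a perfect pairing on $A_G$. Taking the determinant of this pairing shows that $\det(a_i(s))^2\prod_s\chi_s(1)/|\sG|$ is a unit. Now use (D1).
\end{proof}

Write $\WC=R[G]\otimes_K\Gamma$. Let $\EG_\lambda$ consist of the $f\in\EG(G)$ that send $1\otimes\Gamma$ into $K\lambda K\otimes\Gamma$. Then $\EG(G)=\bigoplus_{\lambda\in\Lambda^+}\EG_\lambda$. Let $LU$ be the standard parabolic subgroup with $L=L_\lambda$. An element of $\EG_\lambda$ has the form
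$$f(1\otimes v)=\sum_{g\in K/(K\cap\lambda K\lambda^{-1})}g\lambda\otimes\phi(g^{-1}v),$$
where $\phi(gv)=(\lambda^{-1}g\lambda)\phi(v)$ for $g\in K\cap\lambda K\lambda^{-1}$. The pairs $(g,\lambda^{-1}g\lambda)$ reduce onto the fibre product of $\sL\sU$ and $\sL\bar\sU$ over $\sL$. Therefore
\begin{equation}\label{eq_Elambda}
\EG_\lambda\simeq\Hom_{\sL}(\Gamma_\sU,\Gamma^{\bar\sU}).
\end{equation}
Since $p$ is invertible, the natural map $\Gamma^{\bar\sU}\to\Gamma_\sU$ is bijective \cite[Thm.~2.4]{HL}. By (D2) we obtain an isomorphism $\EG_\lambda\simeq A_L$. In particular $\EG(G)$ is a free $R$-module.

For any standard parabolic subgroup $P=MU$, the Iwasawa decomposition and (D2) identify the normalized Jacquet module $r_P\WC$ with $\ind_{M\cap K}^M\Gamma_M$. This gives ring homomorphisms $r_P:\EG(G)\to\EG(M)$, transitive in $P$. Let $\cc=(M,\chi)$ be a cuspidal pair. By \eqref{eq_Elambda} for $M$, the summand $\ind_{M\cap K}^M\chi$ is stable under $\EG(M)_\CC$, which acts on it through $\CC[\Lambda_M]$. We obtain a homomorphism
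$$\EG(G)_\CC\to\CC[\Lambda_M],\qquad f\mapsto f_\cc .$$
By Frobenius reciprocity, $\Hom_G(\WC,i_P\tau_{\cc,\omega})$ is a line, and $f$ acts on it by $f_\cc(\omega)$.

\begin{proposition}\label{prop_lt}
Let $\lambda\in\Lambda^+$. There is an isomorphism of $R$-modules $\lt_\lambda:\EG_\lambda\to A_{L_\lambda}$ such that, for $f\in(\EG_\lambda)_\CC$ and every cuspidal pair $\cc=(M,\chi)$ with class $s$,
\begin{enumerate}
\item $f_\cc$ is supported on $\{\nu\in\Lambda_M,\ \nu\preceq\lambda\}$;
\item if $M\subset L_\lambda$, the coefficient of $\lambda$ in $f_\cc$ is $\lt_\lambda(f)(s)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \cite[4.4.4]{BT}, the set $N\nu K\cap K\lambda K$ is empty unless $\nu\preceq\lambda$, and it is the single coset $\lambda K$ when $\nu=\lambda$. The first fact shows that, for every standard $P=MU$, the element $r_P(f)$ is supported on double cosets $(M\cap K)\nu(M\cap K)$ with $\nu\preceq\lambda$. This gives (1).

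Now take the parabolic subgroup $P_\lambda$ with Levi component $L=L_\lambda$. By the second fact, the component of $r_{P_\lambda}(f)$ on $\lambda(L\cap K)$ is $\lambda\cdot a$, where $a\in A_L$ is, up to a power of $\sqrt q$, the composition of $\phi$ with $\Gamma^{\bar\sU}\to\Gamma_\sU$. We put $\lt_\lambda(f)=a$. This is an isomorphism, as we saw above.

If $M\subset L$, this component contributes $a(s)\lambda$ to $f_\cc$, by (D2). Any other component is indexed by some $\mu\preceq\lambda$ whose $W_L^{\Fr}$-orbit does not contain $\lambda$. As $\lambda$ is an extreme point of the convex hull of $W^{\Fr}\lambda$, it is not in the convex hull of that orbit. By (1) for $L$, this component does not contribute to the coefficient of $\lambda$.
\end{proof}

\begin{corollary}\label{cor_PW}
An element $f\in\EG(G)_\CC$ is determined by the $f_\cc$. If all $f_\cc$ are supported on $\{\nu\preceq\lambda\}$, then $f=\sum_{\mu\preceq\lambda}f_\mu$ with $f_\mu\in(\EG_\mu)_\CC$. In that case, for $M\subset L_\lambda$, the coefficient of $\lambda$ in $f_\cc$ is $\lt_\lambda(f_\lambda)(s)$.
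\end{corollary}
\begin{proof}
Let $\mu$ be maximal among the indices with $f_\mu\neq0$. For $M\subset L_\mu$, the proposition shows that the coefficient of $\mu$ in $f_\cc$ is $\lt_\mu(f_\mu)(s)$. Every class in $\SC_{L_\mu}$ comes from a cuspidal pair of $L_\mu$, so one of these coefficients is non-zero. All the assertions follow.
\end{proof}

Finally, these structures depend only on the residue field.

\begin{lemma}\label{lem_transport}
Let $G'=\GG_k(k((t)))$. There is an $R$-linear equivalence between the depth zero categories of $G$ and $G'$ that matches the two objects $\WC$. After extension to $\CC$, it also matches the objects $i_P\tau_{\cc,\omega}$.
\end{lemma}
\begin{proof}
By \cite{MS} and \cite{Lan}, the functor $V\mapsto(V_x)=(V^{G_x^+})$ is an equivalence from the depth zero category to a category of equivariant coefficient systems on the building. These are the systems such that $G_x^+$ acts trivially on $V_x$, and such that $V_{x'}\to(V_x)^{G_{x'}^+}$ is bijective whenever $x$ is a face of $x'$. Restrict to the standard apartment. Such a system then amounts to representations $V_x$ of the finite groups $\sG_x$, transitive identifications of $V_{x'}$ with the Harish-Chandra restriction of $V_x$, and a compatible action of $N_G(T)/T_1$.

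These data can be described in terms of $\GG_k$ alone. The element $\varpi$ identifies $N_G(T)/T_1$ with $\Lambda\rtimes N_\GG(\TT)(k)$. Rescaling each root group by a power of $\varpi$ identifies $\sG_x$ with the rational points of the subgroup of $\GG_k$ generated by $\TT_k$ and by the root groups of the roots that are integral on $x-o$. Under these identifications, $\Lambda$ acts trivially on the finite groups and $N_\GG(\TT)(k)$ acts by conjugation. This gives the equivalence. It matches the objects $\WC$, since they corepresent $V\mapsto\Hom_\sG(\Gamma,V_o)$.

The object $i_P\tau_{\cc,\omega}$ represents the functor
$$V\mapsto\Hom_{\Lambda_M(M\cap K)}\big((r_PV)^{M\cap K_1},\omega\otimes\chi\big).$$
We have $(r_PV)^{M\cap K_1}=V_o^{\sU}$ by \cite[\S6]{MP}. Write $e_J$ for averaging over a group $J$, and $e_x=e_{G_x^+}$. If $\nu\in\Lambda_M$ contracts $U\cap K$, it acts on $V_o^\sU$ as $e_\sU e_o\nu$, up to the modulus character. Such $\nu$ generate $\Lambda_M$. By the consistency relations of \cite{MS}, the map $e_o:V_{\nu o}\to V_o$ is the product of the $e_x$ over the facets met by the segment from $\nu o$ to $o$. Each factor is an inclusion, or an average in some $\sG_x$. So this functor is also described by the data above.
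\end{proof}

\section{Inertial classes}\label{sec_inertia}

In this section $F=k((t))$. A \emph{datum} over $k$ is a triple $(\GG,\TT',\theta)$, where $\GG$ is a reductive $k$-group whose center is a torus and $(\TT',\theta)$ is as in (D3). Put $\chi=\pm R_{\TT'}(\theta)$ and $\Xi=\{\nu(t),\ \nu\in\Lambda_G\}$. Let $\tau=\ind_{\Xi K}^G\chi$, with $\Xi$ acting trivially. Its parameter $\varphi^{\rm FS}_\tau$ has finite image on $I_F$.

\begin{proposition}\label{prop_inertia}
For every $\beta\in I_F$, the elements $\varphi^{\rm FS}_\tau(\beta)$ and $\varphi_\theta(\beta)$ are conjugate in $\HG$.
\end{proposition}

We do not claim that this statement is new. Depth zero parameters have been studied by Eteve, and more recently by Cotner and Feng \cite{CF} and Fu \cite{Fu}. We include a proof of the case that we need. Like the work of Cotner and Feng, it uses congruences that come from automorphisms of prime order. We obtain them in the elementary manner of Treumann and Venkatesh \cite{TV}, from automorphic forms on $\mathbb P^1$ as in \cite{GHS}.

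Let $\mathbb A$ be the adele ring of $k(t)$, and put $K_v=\GG(\OC_v)$. We view $F$ as the completion at $0$. Let $\mathcal H$ be the spherical Hecke algebra of $\GG(\mathbb A^{0,\infty})$ over $\ZZ[\frac1p]$. Let $\Delta$ be the group of those $\delta\in\GG(k(t))$ that are regular at $\infty$ with value $1$ and lie in $\Xi K_0$. Reducing the component in $K_0$ gives a homomorphism $\Delta\to\sG$, $\delta\mapsto\bar\delta$.

\begin{lemma}\label{lem_form}
There is a cuspidal automorphic representation, trivial on $\Xi$ and unramified outside $\{0,\infty\}$, whose component at $0$ is $\tau$, and whose Hecke character $a$ satisfies
\begin{equation}\label{eq_hecke}
a(h)\chi(g)=\sum_{\delta\in\Delta}h(\delta)\chi(\bar\delta^{-1}g)\qquad(h\in\mathcal H,\ g\in\sG).
\end{equation}
\end{lemma}
\begin{proof}
Consider the $\Xi$-invariant automorphic functions that are spherical outside $\{0,\infty\}$, have principal level one at $0$ and $\infty$, and are $\chi$-isotypic under $K_0$. The classification of bundles on $\mathbb P^1$ gives
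$$\GG(\mathbb A)=\coprod_{\lambda\in\Lambda^+}\GG(k(t))\,\lambda(t)_0\prod_vK_v .$$
Suppose that $\lambda$ is not central, and let $\sU$ be the unipotent radical on whose roots $\lambda$ is negative. For $u\in\sU$, the rational element $\lambda(t)u\lambda(t)^{-1}$ is regular outside $0$ and equals $1$ at $\infty$. As $\chi$ is cuspidal, our functions vanish on the double coset of $\lambda$.

The remaining cosets show that our space is the irreducible representation $\chi\boxtimes\chi^\vee$ of $\sG\times\sG$. So $\mathcal H$ acts on it by a character $a$. It generates copies of $\tau$ at $0$, hence consists of cusp forms. It contains the function whose value at $(g_0,g_\infty)\in K_0\times K_\infty$ is $\chi(\bar g_\infty^{-1}\bar g_0)$.

Apply $h$ to this function and evaluate at $(g,1)$. The cosets in $\GG(\mathbb A^{0,\infty})/\prod_vK_v$ that contribute are those of the elements of $\Delta$. Distinct elements give distinct cosets, because a map $\mathbb P^1\to\GG$ is constant. This proves \eqref{eq_hecke}.
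\end{proof}

In particular $a(h)$ is the eigenvalue on $\chi$ of a central element of $\ZZ[\frac1p][\sG]$, so it lies in $R$.

Write $k_m$ for the extension of degree $m$. Let $m$ be even and such that $\TT'$ splits over $k_{m/2}$. For a representation $V$ of $\HG$ and $y\in\bar k^\times$ with $k(y)\supset k_m$, let $h_{V,y}\in\mathcal H$ be the function at $y$ whose Satake transform is the character of $V$. By \cite{Laf}, $a(h_{V,y})$ is the trace on $V$ of the Frobenius at $y$, in a global parameter.

Consider two data, over finite extensions of $k$, with $\HG_2\subset\HG_1$. Fix a prime $\ell\neq p$ and a place above it. We say that the data are \emph{congruent modulo $\ell$} if, for all $\beta\in I_F$, the prime-to-$\ell$ parts of $\varphi^{\rm FS}_{\tau_1}(\beta)$ and $\varphi^{\rm FS}_{\tau_2}(\beta)$ are conjugate in $\HG_1$. This holds as soon as, for some $m$,
\begin{equation}\label{eq_crit}
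a_1(h_{V,y})\equiv a_2(h_{V,y})\quad\text{for all representations $V$ of $\HG_1$ and all $y$ with }k(y)\supset k_m .
\end{equation}
Indeed, by Chebotarev's theorem, the traces of the two global $\ell$-adic parameters are then congruent on the fundamental group of $\mathbb P^1_{k_m}-\{0,\infty\}$, hence on $I_F$. By (FS3) and (FS4), the traces of the two elements $\varphi^{\rm FS}_{\tau_i}(\beta)$ are congruent on every $V$. As these elements have finite order, their prime-to-$\ell$ parts are conjugate.

\begin{lemma}\label{lem_levi}
Let $x\in\TT'(k)$ have prime order $\ell>|W|$, and suppose that its centralizer $\HH$ is a Levi subgroup over $\bar k$. Then $(\GG,\TT',\theta)$ is congruent modulo $\ell$ to a datum $(\HH,{}^v\TT',{}^v\theta)$ with $v\in\sG$.
\end{lemma}
\begin{proof}
The center of $\HH$ is a torus, and $\HH$ has the same lattice $\Xi$ as $\GG$ because $\TT'$ is elliptic. Conjugation by $x$ acts on $\Delta$, and its fixed points form the group $\Delta_\HH$. For $g\in\HH(k)$, formula \eqref{eq_hecke} gives
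\begin{equation}\label{eq_smith}
a(h)\chi(g)\equiv\sum_{\delta\in\Delta_\HH}h(\delta)\chi(\bar\delta^{-1}g)\pmod\ell .
\end{equation}
Let $v$ run over the cosets in $\HH(k)\backslash\sG$ such that ${}^v\TT'\subset\HH$. There are between $1$ and $|W|$ of them, since they are determined by $v^{-1}xv\in\TT'$. If $g\in\HH(k)$ is $\ell$-regular, the character formula \cite[Thm.~4.2]{DL} gives $R^\GG_{\TT'}(\theta)(xg)=\sum_vR^\HH_{{}^v\TT'}({}^v\theta)(xg)$. The value of a character modulo $\ell$ depends only on the $\ell$-regular part of its argument. Hence
$$R^\GG_{\TT'}(\theta)|_{\HH(k)}\equiv\sum_vR^\HH_{{}^v\TT'}({}^v\theta)\pmod\ell .$$
This function is non-zero modulo $\ell$, because each summand is $1$ at a regular unipotent element \cite[Thm.~9.16]{DL}.

By \eqref{eq_smith}, it is an eigenvector, with eigenvalues $a(h)$, for the commuting operators defined by the restrictions $h|_\HH$. The summand of index $v$ is also an eigenvector, with eigenvalues $a_v(h|_\HH)$. So there is one $v$ such that $a(h)\equiv a_v(h|_\HH)$ for all $h$.

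It remains to compare Satake transforms. Over $k(y)$, the group $\HH$ is a Levi component of a parabolic subgroup, with radical $U$. The corresponding function for $\HH$ is the normalized constant term of $h_{V,y}$, which is a sum over $U(F_y)/U(\OC_y)$. On this set $x$ fixes only the trivial coset. The modulus character is trivial modulo $\ell$, since $\ell$ divides $q^{m/2}-1$. So $h_{V,y}|_\HH$ is congruent to the corresponding function for $\HH$, and \eqref{eq_crit} holds.
\end{proof}

\begin{lemma}\label{lem_bc}
Let $n$ be a prime that does not divide $pm|\sG|$, and let $\theta_n$ be the composition of $\theta$ with the norm $\TT'(k_n)\to\TT'(k)$. Then $(\GG_{k_n},\TT'_{k_n},\theta_n)$ is a datum, and it is congruent to $(\GG,\TT',\theta)$ modulo $n$.
\end{lemma}
\begin{proof}
As $n$ is prime to $m$, the torus $\TT'$ remains elliptic and $\Xi$ is unchanged. Also $\varphi_{\theta_n}=\varphi_\theta$. Let $c$ generate $\mathrm{Gal}(k_n/k)$. We first show that
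\begin{equation}\label{eq_glaub}
R_{\TT'}(\theta_n)(g)\equiv R_{\TT'}(\theta)(g)^n\pmod n\qquad(g\in\sG).
\end{equation}
Compute the left side with the Deligne--Lusztig variety $Y$ of a $c$-stable Borel subgroup of $\mathrm{Res}_{k_n/k}\GG$. Then $Y^c$ is a Deligne--Lusztig variety for $\GG$. Modulo $n$, the left side is the trace of $cg$ on the $\theta_n$-part of $H_c^*(Y)$. Now $|\TT'(k_n)|\equiv|\TT'(k)|$ is prime to $n$, so each element of $c\TT'(k_n)$ is $\TT'(k_n)$-conjugate to $ct_0$ for a unique $t_0\in\TT'(k)$. By \cite[Thm.~3.2]{DL}, the Lefschetz number of $c(g,t_0)$ on $Y$ is that of $(g,t_0)$ on $Y^c$. Our trace is therefore $R_{\TT'}(\theta^n)(g)$. As Lefschetz numbers are integers, this is congruent to $R_{\TT'}(\theta)(g)^n$.

Denote by $a_n$, $\chi_n$ and $\Delta_n$ the objects attached to the new datum. Suppose that $k(y)\supset k_{mn}$. Then the place $y$ splits into $n$ places over $k_n$. Put $h=h_{V,y}$, and let $h'$ be the product of its $n$ conjugates under $c$. Since $\chi_n$ is $c$-invariant, $a_n(h')=a_n(h)^n$. The fixed points of $c$ on $\Delta_n$ form $\Delta$, and $h'(\delta)=h(\delta)^n$ for $\delta\in\Delta$. By \eqref{eq_hecke} and \eqref{eq_glaub},
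$$a_n(h)^n\chi_n(1)\equiv\sum_{\delta\in\Delta}h(\delta)^n\chi_n(\bar\delta^{-1})\equiv\pm\big(a(h)\chi(1)\big)^n\pmod n,$$
and $\chi_n(1)\equiv\pm\chi(1)^n$ with the same sign. As $\chi(1)$ is prime to $n$, we get $a_n(h)\equiv a(h)$. This is \eqref{eq_crit}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_inertia}]
We use induction on $\dim\GG$, for all finite fields at once. For tori the result is part of (FS2). Otherwise, choose a prime $n$ that is larger than $p$, $m$, $|\sG|$ and the orders of $\varphi^{\rm FS}_\tau(I_F)$ and $\varphi_\theta(I_F)$, and large in terms of the root datum.

The order of $(\TT'\cap\GG_{\rm der})(k_n)$ is divisible by the value at $q$ of the $dn$-th cyclotomic polynomial, for some $d$ dividing $m$. By Zsigmondy's theorem, this group contains an element $x$ of prime order $\ell\equiv1\pmod n$. Since $\ell>n$ is large, $x$ is not central and its centralizer $\HH$ is a Levi subgroup over $\bar k$ \cite{St}.

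Let $\tau_n$ be the representation attached to the datum over $k_n$. By Lemma \ref{lem_bc}, the prime-to-$n$ part of $\varphi^{\rm FS}_{\tau_n}(\beta)$ is conjugate to $\varphi^{\rm FS}_\tau(\beta)$. By Lemma \ref{lem_levi} and the induction hypothesis for $\HH$, its prime-to-$\ell$ part is conjugate to $\varphi_\theta(\beta)$. Both of these elements have order prime to $n\ell$. So both are conjugate to the prime-to-$n\ell$ part of $\varphi^{\rm FS}_{\tau_n}(\beta)$.
\end{proof}

\begin{corollary}\label{cor_FS}
If $F=k((t))$, the Fargues--Scholze parameter of $\tau_{\cc,\omega}$ is $\varphi_{\cc,\omega}$.
\end{corollary}
\begin{proof}
Apply the proposition to $M$. The representation $\tau_{\cc,\omega}$ is an unramified twist of $\tau$, so its parameter is tame and is conjugate to some $(s,\Phi)$. Compatibility with central characters gives $\nu(\Phi)=\omega(\nu)$ for all $\nu\in\Lambda_M$. These conditions characterize $\varphi_{\cc,\omega}$.
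\end{proof}

\section{The isomorphism and its consequences}\label{sec_proof}

\subsection{Proof of Theorem \ref{thm_main} when the center is a torus}
We must construct an isomorphism with
\begin{equation}\label{eq_char}
\LL_G(r)_\cc=r_\cc\qquad\text{for all }r\text{ and }\cc .
\end{equation}
By Corollary \ref{cor_PW} there is at most one. The scheme $Z^1$ and its points $\varphi_{\cc,\omega}$ depend only on $\GG_k$. By Lemma \ref{lem_transport}, we may therefore assume that $F=k((t))$.

\emph{Step 1: the map.} Let $r\in\RG(G)$, and choose $\ell\neq p$ and an isomorphism $\iota:\CC\simeq\Ql$. The tame parameters form an open and closed part of the space of all parameters. So $r$, extended by zero, defines by (FS1) an element of $\ZG_{\Zl}(G)$. Let $f\in\EG(G)\otimes_{R,\iota}\Zl$ be its action on $\WC$. By (FS2) and Corollary \ref{cor_FS}, we have $f_\cc=r_\cc$ for all $\cc$.

By Corollary \ref{cor_PW}, the element $\iota^{-1}(f)\in\EG(G)_\CC$ is independent of $\ell$ and $\iota$. Its coordinates in an $R$-basis are complex numbers that every $\iota$ sends into $\Zl$, for every $\ell\neq p$. Hence they lie in $R$. We obtain a homomorphism $\LL_G:\RG(G)\to\EG(G)$ satisfying \eqref{eq_char}. It is injective by Lemma \ref{lem_inj}.

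\emph{Step 2: degree zero.} Let $b\in R[\HT]^W$ and let $r(\sigma,\Phi)=b(\sigma)$. Then $r_\cc$ is the constant $b(s)$. By Corollary \ref{cor_PW}, $\LL_G(r)$ lies in $\EG_0\simeq A_G$, where it is the function $s\mapsto b(s)$. Hence $B_G\subset A_G$. By Lemmas \ref{lem_discB} and \ref{lem_discA}, the square of the determinant of this inclusion is a unit. So $B_G=A_G$. The same argument applies to each standard Levi subgroup $L$, whose center is again a torus. Thus $R[\HT]^{W_L}\to A_L$ is surjective for every $L$.

\emph{Step 3: surjectivity.} We show by induction on $\lambda\in\Lambda^+$ that the image of $\LL_G$ contains $\EG_\lambda$. Let $f\in\EG_\lambda$ and $L=L_\lambda$. By Step 2, some $b\in R[\HT]^{W_L}$ has image $\lt_\lambda(f)$ in $A_L$. By Proposition \ref{prop_trace} and Corollary \ref{cor_PW}, the element $\LL_G(r_{\lambda,b})$ lies in $\bigoplus_{\mu\preceq\lambda}\EG_\mu$, and its component of index $\lambda$ is $f$. The other components lie in the image by induction. Hence so does $f$. \qed

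\subsection{Proof of Theorem \ref{thm_main} in general}
Let $\mathbb D$ be the unramified torus $\tilde\GG/\GG$, and let $\mathcal D$ be the group of complex characters of $D/D_1$. By class field theory for tori, $\mathcal D$ is the group of classes of tame parameters with values in $\hat D$. It acts by twisting on $\RG(\tilde G)_\CC$ and on $\EG(\tilde G)_\CC$. The isomorphism $\LL_{\tilde G}$ is equivariant, because the two conditions that define $\varphi_{\cc,\omega}$ are compatible with twisting. It suffices to identify the invariant elements of $\RG(\tilde G)$ and $\EG(\tilde G)$ with $\RG(G)$ and $\EG(G)$.

The dual group of $\tilde\GG$ is a central extension of $\HG$ by $\hat D$. A point $(\sigma,\Phi)$ of $Z^1$ lifts locally to a pair that satisfies the defining relation up to an element of $\hat D$. The isogeny $d\mapsto\Fr(d)d^{-q}$ allows us to remove this defect locally for the flat topology. So the space of tame parameters of $\tilde\GG$ is a torsor over $Z^1$ under the flat group of tame parameters of $\mathbb D$. Invariance of a function can be tested on complex points. By descent, the invariant elements of $\RG(\tilde G)$ form $\RG(G)$.

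By Lemma \ref{lem_W}, $\EG(\tilde G)$ is the Hecke algebra of $(\tilde I^+,\psi)$. Its invariant elements are the functions supported on the preimage of $D_1$, which is $G\tilde T_1$. Restriction to $G$ identifies them with the elements of the Hecke algebra of $(I^+,\psi)$ that are invariant under conjugation by $\tilde T_1$. This last condition is automatic. Indeed, each double coset of $I^+$ has a representative $g\in N_G(T)$, and the $\tilde T_1$-conjugates of $g$ lie in $gT_1$. So the invariant elements of $\EG(\tilde G)$ form $\EG(G)$.

We obtain an isomorphism $\LL_G$. Every character of $\RG(G)_\CC$ extends to $\RG(\tilde G)_\CC$, so every generic $\pi$ of depth zero occurs in a generic $\tilde\pi$ of depth zero. The two representations have the same Whittaker line, so $\LL_G$ has the required property. It is unique because $\EG(G)$ is torsion free and $\EG(G)_\CC$ is reduced. If $F$ has characteristic $p$, then $\varphi_\pi=\varphi^{\rm FS}_\pi$ by Corollary \ref{cor_FS} and (FS2). \qed

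\subsection{Proof of the corollaries}
Since $\WC$ is finitely generated and projective, its endomorphism ring commutes with every base change. For an algebraically closed field $C$, the functor $\Hom_G(\WC_C,-)$ induces a bijection from the irreducible quotients of $\WC_C$ to the simple $\EG(G)_C$-modules. The former are the generic irreducible representations of depth zero, by Lemma \ref{lem_W}. The latter are the $C$-points of $\mathrm{Spec}\,\RG(G)$, that is, the closed orbits in $Z^1(C)$, or the classes of semisimple tame parameters \cite[\S4]{DHKM1}. This proves Corollary \ref{cor_modl}.

In the setting of Corollary \ref{cor_families}, the module $\WC_{R'}$ is admissible over the Bernstein center by \cite[Thm.~1.2]{DHKM2}. The center acts through $\EG(G)_{R'}$, so $V_\varphi$ is admissible over $R'$. Moreover $(V_\varphi)_{N,\psi}=\Hom_G(\WC,V_\varphi)=R'$. An irreducible quotient of a geometric fibre is a quotient of $\WC_C$ with a prescribed character of $\EG(G)$. It is therefore the representation given by Corollary \ref{cor_modl}, and it occurs once.

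Finally, assume that the center is a torus. If $F=k((t))$, the element of the depth zero center used in Step 1 is independent of $\ell$ and $\iota$, by (FS3). The argument of that step, applied to the endomorphism ring of a finitely generated projective generator, shows that it lies in $\ZG_R(G)_0$. With Lemma \ref{lem_transport}, we obtain for every $F$ a factorization
$$\RG(G)\to\ZG_R(G)_0\to\EG(G)$$
of $\LL_G$. So $\RG(G)$ is a retract of the center. Over $\overline\FF_\ell$, every central idempotent acts on $\WC$ by an idempotent of $\EG(G)_{\overline\FF_\ell}$, and the factorization shows that every such idempotent arises. These idempotents correspond to the open and closed subsets of $Z^1_{\overline\FF_\ell}$, because $\HG$ is connected. This proves Corollary \ref{cor_blocks}. \qed

\end{document}
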